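# The least dimension of a nilpotent fundamental group under nonnegative Ricci curvature and small diameter growth

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\Gamma$ be a finitely generated, torsion-free, nonabelian nilpotent group whose lower central quotients have ranks $d_1,\dots,d_s$. We prove that $\Gamma$ is the fundamental group of an open $n$-manifold with $\mathrm{Ric}\ge0$ and sublinear diameter growth if and only if $n\ge 2+\sum_i(2i-1)^2d_i$. The lower bound needs only small linear diameter growth. In particular, such manifolds have virtually abelian fundamental group in all dimensions $n\le12$. This is sharp and answers a question of Navarro, Pan and Zhu.

## 1. Results

Let $M$ be an open (complete, connected, noncompact) $n$-manifold with $\mathrm{Ric}\ge0$, and let $p\in M$. Put
$$\operatorname{dg}(M)=\limsup_{R\to\infty}\frac{\operatorname{diam}\partial B_R(p)}{R},$$
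with diameters measured in $M$. The diameter growth is *sublinear* if $\operatorname{dg}(M)=0$.

**Previous results.** Wei [We] realized every finitely generated torsion-free nilpotent group as the fundamental group of an open manifold with $\mathrm{Ric}>0$, in large dimension. Milnor [Mi] and Anderson [An] bounded the dimension from below by the growth degree of the group. Sormani [So] proved that $\pi_1(M)$ is finitely generated when $\operatorname{dg}(M)$ is small.

The best previous bound in terms of rank and step is due to Navarro, Pan and Zhu [NPZ1], building on [Pa]. If $\operatorname{dg}(M)=0$ and $\pi_1(M)$ contains a torsion-free nilpotent group of rank $k$ and step $s\ge2$, then
$$n\ge 4s(s-1)+k+1. \tag{1.1}$$
Hence $\pi_1(M)$ is virtually abelian if $n\le 11$. They realized the Heisenberg group $H^3(\mathbb Z)$ in dimension $13$ and asked whether it occurs in dimension $12$. For virtual abelianness under volume growth hypotheses, see [NPZ2, Hu].

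**New results.** For a finitely generated nilpotent group $\Gamma$, let $\Gamma_1=\Gamma$, $\Gamma_{i+1}=[\Gamma,\Gamma_i]$ and $d_i=\operatorname{rank}\Gamma_i/\Gamma_{i+1}$. Define
$$\mathcal W(\Gamma)=\sum_{i\ge1}(2i-1)^2d_i .$$

**Theorem A.** *There is $\varepsilon(n)>0$ with the following property. Let $M^n$ be open, with $\mathrm{Ric}\ge0$ and $\operatorname{dg}(M)<\varepsilon(n)$. If $\pi_1(M)$ contains a finitely generated, torsion-free, nonabelian nilpotent group $\Gamma$, then*
$$n\ge \mathcal W(\Gamma)+2 .$$

**Theorem B.** *For every such group $\Gamma$ and every $n\ge\mathcal W(\Gamma)+2$, there is an open $n$-manifold with $\mathrm{Ric}>0$, sublinear diameter growth and fundamental group $\Gamma$.*

**Corollary C.** *Let $M^n$ be open, with $\mathrm{Ric}\ge0$ and $\operatorname{dg}(M)<\varepsilon(n)$.*

1. *If $\pi_1(M)$ contains a torsion-free nilpotent group of rank $k$ and step $s\ge2$, then $n\ge\frac43(s^3-s)+k+2$. This is sharp for all $s\ge2$ and $k\ge s+1$.*
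2. *If $n\le12$, then $\pi_1(M)$ is virtually abelian.*

*Proof.* The group $\pi_1(M)$ is finitely generated and virtually nilpotent (see §2). We have $\mathcal W=k+4\sum i(i-1)d_i\ge k+\frac43(s^3-s)\ge 11$. The first inequality is an equality for $(\mathbb Z^s\rtimes\mathbb Z)\times\mathbb Z^{k-s-1}$, where $\mathbb Z$ acts by one unipotent Jordan block. ∎

Theorem A improves (1.1) for every group, under a weaker hypothesis. For example:

| Group | Bound (1.1) | Exact least dimension |
|---|---|---|
| $H^3(\mathbb Z)$ | 12 | 13 |
| free two-step nilpotent on three generators | 15 | 32 |
| rank 4, step 3 | 29 | 38 |

We do not settle whether the diameter hypothesis can be dropped altogether.

**Outline.** Suppose the transversal directions of an end grow like $r^{a_j}$. The radial Riccati inequality then reads $\sum_j(1-2a_j)^2\le n-1$. Directions coming from $\Gamma_i$ should have $a_j\le1-i$, which suggests $n\ge\mathcal W+1$. The idea of keeping individual directions in the Riccati inequality comes from [NPZ1], who apply it on asymptotic cones.

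To exclude $n=\mathcal W+1$ we need errors that are summable over dyadic scales, so we work on $M$ itself. Section 3 constructs a radial function with an exact averaged Riccati inequality, in the spirit of [Co]. Section 4 represents the lower central series by co-closed $1$-forms. All errors are then bounded by the relative diameters of spheres. Section 5 shows that these diameters are summable when the Riccati inequality is nearly sharp. Section 6 combines these steps.

## 2. Reduction

Write $r=d(p,\cdot)$, $B_R=B_R(p)$, $S_R=\{r=R\}$, $V(R)=\operatorname{vol}B_R$ and $D(R)=\sup_{t\le R}\operatorname{diam}S_t$. Fix a ray $\sigma$ from $p$. On the universal cover $(\tilde M,\tilde p)$ put $|\gamma|=d(\tilde p,\gamma\tilde p)$ and $\Pi(R)=\{\gamma\in\pi_1(M):|\gamma|\le R\}$.

Constants $c,C$, and those implicit in $\asymp$ and $O(\cdot)$, depend only on $n$. Constants $c_M,C_M$ may depend on $M$, but not on the scale. "Large" may depend on $M$. In §§2–6 we assume
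$$D(R)\le\varepsilon R\quad\text{for all large }R, \tag{2.1}$$
where $\varepsilon$ is small in terms of $n$.

We freely use Bishop–Gromov comparison, the bound $V(R)\ge c_MR$, the Cheng–Yau gradient estimate, and the scale-invariant Poincaré and Sobolev inequalities on balls [SC]. We also use the following two estimates.

* *Excess estimate* [AG]. Suppose $x$ is within $h$ of a minimal geodesic $x_0x_1$ and at distance at least $L\ge2h$ from both endpoints. Then $d(x,x_0)+d(x,x_1)-d(x_0,x_1)\le8(h^n/L)^{1/(n-1)}$.
* *Segment inequality* [CC]. For $f\ge0$ and a ball $B$ of radius $a$, we have $\iint_{B\times B}\big(\int_{xy}f\big)\le Ca\operatorname{vol}(B)\int_{2B}f$. The inner integral is along the minimal geodesic from $x$ to $y$.

The first lemma is a variant of Sormani's argument [So].

**Lemma 2.1.** *For large $R$, every element of $\Pi(2R)$ is a product of at most $C$ elements of $\Pi(R)$. In particular, $\pi_1(M)$ is finitely generated.*

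*Proof.* Fix $h\in(0,\frac1{10})$ with $8(2h)^{n/(n-1)}<h$, and assume $\varepsilon\le h$. Let $|\gamma|=2L$ be large, and let $m$ be the midpoint of a minimal geodesic from $\tilde p$ to $\gamma\tilde p$.

Suppose $m$ is at distance at least $(1-h/2)L$ from the orbit of $\tilde p$. Then some lift $x$ of $\sigma((1+h/2)L)$ satisfies $d(x,m)\le hL+D(L)\le2hL$. Its excess is at least $hL$, contradicting the excess estimate.

So $d(m,\gamma'\tilde p)<(1-h/2)L$ for some $\gamma'$. Both $\gamma'$ and $\gamma'^{-1}\gamma$ then have length at most $(1-h/4)|\gamma|$. Iterate. ∎

**Lemma 2.2.** *Given $m$ and $\eta\in(0,1)$, there is $\varepsilon=\varepsilon(n,m,\eta)$ such that (2.1) implies the following. Every connected one-ended cover $\pi:\hat M\to M$ of degree at most $m$ satisfies (2.1) with $\eta$ in place of $\varepsilon$.*

*Proof.* Let $\sigma_i$ be the lifts of $\sigma$. Each $x\in\hat M$ is within $D(t)$ of some $\sigma_i(t)$, where $t=r(\pi x)$. Moreover, $r\circ\pi$ differs from the distance to a base point by a bounded amount.

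We claim that for small $\varepsilon$ and large $t$, no ratio $d(\sigma_i(t),\sigma_j(t))/t$ lies in $[\eta/4,1]$. Otherwise, rescaling counterexamples with $\varepsilon\to0$ gives a Ricci limit space that is a union of at most $m$ rays from one point, two of which are neither equal nor opposite. But a noncompact Ricci limit space of Hausdorff dimension one is a line or a half-line [Ho]. This proves the claim.

By continuity, "the ratio is less than $\eta/4$" is an equivalence relation on the lifts, independent of large $t$. Two classes would give $\hat M$ two ends. So there is one class, and large spheres have diameter at most $(\eta/4+2\varepsilon)R+C_M$. ∎

For a nilpotent Lie algebra $\mathfrak n$ with lower central series $\mathfrak n_i$, put $d_i=\dim\mathfrak n_i/\mathfrak n_{i+1}$ and define $\mathcal W(\mathfrak n)$ as before. It equals $\mathcal W$ of any lattice in the corresponding simply connected group. The formula
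$$\mathcal W(\mathfrak n)=\dim\mathfrak n+8\sum_{i\ge2}(i-1)\dim\mathfrak n_i$$
shows that $\mathcal W$ does not increase on passing to a subalgebra.

**Proposition 2.3.** *Assume (2.1) with $\varepsilon$ small in terms of $n$. Let $\rho:\pi_1(M)\to N$ be a homomorphism onto a lattice in a nonabelian simply connected nilpotent Lie group with Lie algebra $\mathfrak n$. Then $n\ge\mathcal W(\mathfrak n)+2$.*

*Proof of Theorem A from Proposition 2.3.* By [KW], $\pi_1(M)$ has a nilpotent subgroup $\Lambda$ of index at most $C(n)$. It is finitely generated by Lemma 2.1. Let $N$ be the Malcev completion of $\Lambda/\text{torsion}$. The Lie algebra of the completion of $\Gamma$ embeds in $\mathfrak n$, so $\mathfrak n$ is nonabelian and $\mathcal W(\Gamma)\le\mathcal W(\mathfrak n)$.

The cover $\tilde M/\Lambda$ has one end. Otherwise it would be the product of a line and a closed manifold, and $\Lambda$ would be virtually abelian [CG]. Now apply Lemma 2.2 and Proposition 2.3 to this cover. ∎

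Sections 3–6 prove Proposition 2.3. By [Mi], $\dim\mathfrak n\le n$.

## 3. A radial function

Let $\psi$ be minus a Green function with pole $p$, constructed as in [LT]. Thus $\Delta\psi$ is the unit mass at $p$. Up to additive constants, $-\psi$ is a locally smooth limit on $M\setminus\{p\}$ of the Dirichlet Green functions of an exhaustion. This does not require nonparabolicity.

Let $\psi_-(R)$ and $\psi_+(R)$ be the minimum and maximum of $\psi$ on $S_R$. The maximum principle, the coarea formula and Fatou's lemma, applied to the approximations, give
$$\psi\le\psi_+(R)\text{ on }B_R,\qquad \psi\ge\psi_-(R)\text{ off }B_R,\qquad \int_{\{s_1<\psi<s_2\}}|\nabla\psi|^2\le s_2-s_1. \tag{3.1}$$
Put $G(R)=R^2/V(R)$.

**Lemma 3.1.** *For large $r$ we have $|\nabla\psi|\le Cr/V(r)$. For large $t_1\le t_2$,*
$$\psi_-(t_2)-\psi_+(t_1)\ge\frac{(t_2-t_1)t_2}{nV(t_2)}-C\sum_{i=1,2}\frac{D(t_i)t_i}{V(t_i)}. \tag{3.2}$$
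*In particular,*
$$\psi_-(2R)-\psi_+(R)\asymp G(R)\asymp\psi_+(2R)-\psi_-(R). \tag{3.3}$$

*Proof.* Suppose $a=\psi_-(2R)-\psi_+(R)>0$, and truncate $\psi$ at these two values. The result has energy at most $a$. It is constant on $B_R$ and on $B_{4R}\setminus B_{2R}$, and both sets have volume $\asymp V(R)$. The Poincaré inequality gives $a^2V(R)\le CR^2a$, so $a\le CG(R)$.

Write $\operatorname{osc}=\psi_+-\psi_-$. The function $\psi-\psi_-(R)$ is nonnegative and harmonic off $B_R$. By (2.1), any two points of $\{3R/2\le r\le3R\}$ are joined in $\{r\ge5R/4\}$ by a path of length at most $CR$. The Cheng–Yau estimate therefore gives
$$R|\nabla\psi|\le C\big(G(R)+\operatorname{osc}(R)\big)\quad\text{on }\{3R/2\le r\le3R\}.$$
Hence $u=\operatorname{osc}/G$ satisfies $u(2R)\le C\varepsilon(1+u(R))$. So $u\le1$ for large $R$, and the gradient bound follows. That bound in turn gives $\operatorname{osc}(t)\le CD(t)t/V(t)$.

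Testing $\Delta\psi$ against a truncation of $r$ gives $\int_{\{t_1<r<t_2\}}\langle\nabla\psi,\nabla r\rangle=t_2-t_1$. Bishop–Gromov gives
$$V(t_2)-V(t_1)\le n(t_2-t_1)V(t_2)/t_2. \tag{3.4}$$
By Cauchy–Schwarz and (3.1), $\psi_+(t_2)-\psi_-(t_1)\ge(t_2-t_1)t_2/(nV(t_2))$. Subtracting the two oscillations proves (3.2). ∎

By (3.3), $\psi$ is a proper map from $M\setminus\{p\}$ onto an interval $(-\infty,s_\infty)$. On each regular level set, $|\nabla\psi|$ times area is a probability measure. For $f\in C^1$, let $\bar f$ denote the average of $f$ with respect to this measure. The divergence theorem gives $\bar f(s_2)-\bar f(s_1)=\int_{\{s_1<\psi<s_2\}}\langle\nabla f,\nabla\psi\rangle$, so $\bar f$ extends to an absolutely continuous function.

Let $I=\overline{|\nabla\psi|^2}$. By Bochner's formula,
$$I'(s_2)-I'(s_1)=\int_{\{s_1<\psi<s_2\}}\Delta|\nabla\psi|^2\ge2\int_{\{s_1<\psi<s_2\}}|\nabla^2\psi|^2. \tag{3.5}$$
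Level sets of $\psi$ have measure zero, so $I$ is $C^1$ and convex.

Moreover, $I$ is nonincreasing. Otherwise $I,I'\ge c_M$ near $s_\infty$. Since $I(\psi)\le C(r/V(r))^2\le C_M$, this forces $s_\infty<\infty$. It also forces $G(R)\to\infty$, contradicting (3.3).

For $J=(\psi_+(R),\psi_-(2R))$ we have $\int_JI=\int_{\{\psi\in J\}}|\nabla\psi|^4\ge|J|^2/V(2R)$. So $I(\psi_+(R))\ge c(R/V(R))^2$, and therefore
$$I(\psi)\asymp (r/V(r))^2\quad\text{for large }r. \tag{3.6}$$

Fix $s_0$. Define $b=\int_{s_0}^{\psi}I^{-1/2}$ on $\{\psi\ge s_0\}$, and $b=0$ elsewhere. This function is $C^2$ where it is positive. Set
$$A(b)=I(\psi)^{-1/2},\qquad H=A'/A,\qquad d\nu=\frac{d\mathrm{vol}}{A(b)},$$
and write $\Omega_t=\{b\le t\}$ and $\Omega[t,t']=\{t\le b\le t'\}$. From now on, $\bar f$ is regarded as a function of the value $t$ of $b$.

**Proposition 3.2.** *The following hold where $b$ is large.*

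(a) *$b\asymp r$, $|\nabla b|\le C$, $A(b)\asymp V(r)/r$ and $0\le H(t)\le C/t$.*

(b) *$\Delta b=H(b)|\nabla b|^2$, so $\nabla b$ is divergence-free for $\nu$. Also $\overline{|\nabla b|^2}=1$. For compactly supported $\chi$,*
$$\int\chi(b)f|\nabla b|^2d\nu=\int\chi\bar f\,dt,\qquad\int\chi(b)\langle\nabla f,\nabla b\rangle\, d\nu=\int\chi\bar f'\,dt .$$

(c) *For such $\chi\ge0$, we have $\int\chi(b)|\nabla^2b|^2d\nu\le-\int\chi\,dH$.*

(d) *Fix $C_*=C_*(n)\ge1$ with $\Omega_{16R}\subset B_{C_*R}$, and put $\delta(R)=D(C_*R)/R\le C_*\varepsilon$. For $x,y\in\Omega[R/4,16R]$,*
$$d(x,y)\le C|b(x)-b(y)|+C\delta(R)R .$$

*Proof.* Part (b) follows from $\nabla b=A\nabla\psi$ and the coarea formula.

For (c), note that $\nabla^2\psi=A^{-1}(\nabla^2b-H\,db\otimes db)$ and $dI/ds=-2H/A$. So (3.5) becomes
$$\int\chi(b)\,|\nabla^2b-H\,db\otimes db|^2d\nu\le\int\chi\,(H^2dt-dH).$$
Expand the square. By (b), the cross term is $-\int\chi H\,(\overline{|\nabla b|^2})'dt=0$, and the last term is $\int\chi H^2dt$. This proves (c).

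The first three claims of (a) follow from Lemma 3.1 and (3.6). We have $H\ge0$ because $I$ is nonincreasing. By (c), $H$ is nonincreasing, so $\frac t2H(t)\le\log(A(t)/A(t/2))\le C$.

For (d), use $d(x,y)\le|r(x)-r(y)|+D(C_*R)$, and bound $|r(x)-r(y)|$ by (3.2) and (a). ∎

**Scaling convention.** Working *at scale $R$* means replacing $g,b,\nu$ by $R^{-2}g,b/R,\nu/R$, and rescaling $A,H$ accordingly. Statements (b) and (c) are unchanged. We then write $\delta=\delta(R)$, and $\mu$ for the volume measure normalized by $\mu(B_1)=1$.

On $\Omega[\frac14,16]$ we have $\nu\asymp\mu$ and $\|\nabla^2b\|_{L^2}\le C$. A *slab* $\Omega[t,t+h]$ in this region satisfies
$$ch\le\nu(\Omega[t,t+h])\le C(h+\delta). \tag{3.7}$$
The lower bound follows from (a) and (b), and the upper bound from (d) and (3.4). We write $\|\cdot\|_2$ for the norm of $L^2(\Omega[1,4],\nu)$.

**Lemma 3.3.** *At scale $R$, let $f\in C^1(\Omega[\frac12,8])$ satisfy $\|\nabla f\|_{L^2(\nu)}\le1$. Then $\|\bar f'\|_{L^2[1/2,8]}\le1$ and $\|f-\bar f(b)\|_2\le C\delta$. If $\int\chi(b)f\,d\nu=0$ for all $\chi$, then $\|f\|_2\le C\delta$.*

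*Proof.* The bound on $\bar f'$ follows from (b) by duality. It gives $\|\nabla(\bar f(b))\|_{L^2}\le1$.

Let $(v,w)=(f-\bar f(b),|\nabla b|^2)$ for the second claim, and $(v,w)=(f,1)$ for the third. Cover $\Omega[1,4]$ by consecutive slabs $S$ of thickness $\delta$. By (d), each $S$ lies in a ball $B$ of radius $C\delta$, which in turn lies in a slab of thickness $C\delta$. So these balls have bounded overlap, and $\nu(B)\le C\delta$.

The function $v$ has mean zero for the measure $w1_S\nu$, which has bounded density and mass at least $c\delta$. Hence $\int_Bv^2\le C\int_B|v-v_B|^2\le C\delta^2\int_B|\nabla v|^2$, where $v_B$ is the mean of $v$ on $B$. Sum over the slabs. ∎

## 4. Co-closed forms adapted to the group

### Norms on the Lie algebra

Let $K_R\subset\mathfrak n$ be the convex hull of all iterated brackets, of any length $\ge1$ and any bracketing, of elements of $\log\rho(\Pi(R))$. For large $R$ this is a symmetric convex body with $[K_R,K_R]\subset K_R$. Lemma 2.1 and the Baker–Campbell–Hausdorff formula give $K_R\subset K_{2R}\subset CK_R$.

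By John's theorem, choose a Euclidean norm $|\cdot|_R$ whose unit ball is comparable to $K_R$. We use the same symbol for dual and quotient norms. Fix also one Euclidean norm $|\cdot|_0$. Then
$$|[X,Y]|_R\le C|X|_R|Y|_R,\qquad|\cdot|_{2R}\asymp|\cdot|_R,\qquad|X|_R\le C_MR^{-i}|X|_0\ \ (X\in\mathfrak n_i). \tag{4.1}$$
For the last inequality, fix generators $\gamma_l$ of $\pi_1(M)$. Their powers up to order $c_MR$ lie in $\Pi(R)$, and the brackets of length at least $i$ of the elements $\log\rho(\gamma_l)$ span $\mathfrak n_i$.

At scale $R$ we always give $\mathfrak n$ the norm $|\cdot|_R$. In exponential coordinates, the group law is then polynomial with coefficients bounded by $C$. If $F$ is $N$-valued, $\theta=F^{-1}dF$ and $Y=\log F$, then
$$dY=\theta+\sum_{1\le j\le n}c_j(\operatorname{ad}Y)^j\theta \tag{4.2}$$
with universal coefficients $c_j$. This system is triangular. So if $\theta$ is bounded and $F=1$ at some point, then $Y$ and $dY$ are bounded within bounded distance of that point.

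### Construction of the forms

**Lemma 4.1.** *Let $\alpha$ be a co-closed $1$-form. For every compactly supported Lipschitz function $\zeta$,*
$$\int\zeta^2|\nabla\alpha|^2\le C\int\big(\zeta^2|d\alpha|^2+|\nabla\zeta|^2|\alpha|^2\big). \tag{4.3}$$
*Moreover,*
$$\sup_{B_a}|\alpha|^2\le \frac{C}{\operatorname{vol}B_{2a}}\int_{B_{2a}}|\alpha|^2+Ca^2\sup_{B_{2a}}|d\alpha|^2 .$$

*Proof.* Pair the Weitzenböck formula $\nabla^*\nabla\alpha+\mathrm{Ric}\,\alpha=d^*d\alpha$ with $\phi\alpha$, where $\phi\ge0$. This gives
$$\int\phi|\nabla\alpha|^2+\tfrac12\int\langle\nabla\phi,\nabla|\alpha|^2\rangle\le\int\phi|d\alpha|^2+\int|\nabla\phi||\alpha||d\alpha| .$$
Taking $\phi=\zeta^2$ proves (4.3). For the second claim, rescale to $a=1$. The function $v=|\alpha|^2+\sup|d\alpha|^2$ satisfies $\int\langle\nabla\phi,\nabla v\rangle\le C\int(\phi+|\nabla\phi|)v$, so Moser iteration applies. ∎

**Proposition 4.2.** *At each large scale $R$ there is a smooth $\rho$-equivariant map $F$ from the preimage of $B_{2C_*}$ in $\tilde M$ to $N$, with $F(\tilde p)=1$, such that $\theta=F^{-1}dF$ descends to $B_{2C_*}$ and satisfies*
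$$\operatorname{div}\theta=0,\qquad\sup|\theta|+\|\nabla\theta\|_{L^2(\mu)}\le C .$$

We will use the Maurer–Cartan equation $d\theta(v,w)=-[\theta(v),\theta(w)]$.

*Proof.* Let $N_i=\exp\mathfrak n_i$. Given such a map $F'$ to $N/N_i$ over $B_{10a}$, where $1\le a\le C$, we construct one to $N/N_{i+1}$ over $B_a$. Starting from the trivial group, at most $n$ steps are needed. Balls in $\tilde M$ about $\tilde p$ are written $\tilde B$.

In the unscaled metric, a Dirichlet domain gives $\#\Pi(t)V(t)\le\operatorname{vol}\tilde B_{2t}$ and $\operatorname{vol}\tilde B_t\le\#\Pi(2t)V(t)$, as in [An]. Hence $\#\Pi(10t)\le C\#\Pi(t)$.

Choose a smooth cutoff $\zeta$, equal to $1$ on $\tilde B_{5a}$ and supported in $\tilde B_{6a}$, with $|\nabla\zeta|\le C$. Put
$$\phi_\gamma(x)=\zeta(\gamma^{-1}x)\Big/\sum_{\gamma'}\zeta(\gamma'^{-1}x).$$
On $\tilde B_{4a}$ the denominator is at least $\#\Pi(aR)$, and only $\gamma\in\Pi(10aR)$ contribute. So $\sum_\gamma|\nabla\phi_\gamma|\le C$ there.

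Lift $\log F'$ by the isometric linear section $\mathfrak n/\mathfrak n_i\to\mathfrak n/\mathfrak n_{i+1}$ and exponentiate, obtaining $F^\sharp$. Over $B_{4a}$ define
$$F_0(x)=\exp\sum_\gamma\phi_\gamma(x)\log\big(\rho(\gamma)F^\sharp(\gamma^{-1}x)\big).$$
The points being averaged all project to $F'(x)$, so they differ by central elements. The average therefore commutes with left multiplication, and $F_0$ is an equivariant lift of $F'$. On $\tilde B_{4a}$, each contributing logarithm is bounded together with its derivative. So $\theta_0=F_0^{-1}dF_0$ is bounded on $B_{4a}$.

The function $\operatorname{div}\theta_0$ takes values in the central subspace $\mathfrak n_i/\mathfrak n_{i+1}$. Solve $\Delta h=-\operatorname{div}\theta_0$ with zero boundary values on a smooth domain between $B_{2a}$ and $B_{3a}$. Then $\|dh\|_{L^2(\mu)}\le C$.

Let $F=F_0\exp(h+h_0)$, with the central constant $h_0$ chosen so that $F(\tilde p)=1$. Then $\theta=\theta_0+dh$ is co-closed and bounded in $L^2$. By the Maurer–Cartan equation, $d\theta$ depends only on $F'^{-1}dF'$, so it is bounded. Lemma 4.1 gives the required bounds on $B_a$. ∎

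For $\xi\in\mathfrak n^*$ write $\theta^\xi=\xi\circ\theta$. Define
$$q(\xi,\xi')=\langle\theta^\xi,\theta^{\xi'}\rangle,\qquad Q=\bar q,\qquad z=\theta(\nabla b).$$
Since $\theta$ is co-closed on all of $\Omega_{16}$, we have $\int\chi(b)z\,d\nu=0$ for all $\chi$. Lemma 3.3 gives
$$\|q-Q(b)\|_2+\|z\|_2+\big\||\nabla b|^2-1\big\|_2\le C\delta,\qquad\|Q\|_{W^{1,2}[1,4]}\le C. \tag{4.4}$$

A symmetric bilinear form $\Psi$ on $\mathfrak n$ pulls back to a tensor $\theta^*\Psi$ on $M$, whose trace is $\langle\Psi,q\rangle$.

**Lemma 4.3.** *For $\Psi\in W_0^{1,2}([1,4],\operatorname{Sym}^2\mathfrak n^*)$,*
$$\int\langle\Psi,Q'\rangle\,dt=-2\int\langle\nabla^2b,\theta^*\Psi(b)\rangle\,d\nu+O\big(\delta\|\Psi\|_{W^{1,2}}\big).$$

*Proof.* By density we may take $\Psi$ smooth. Let $\mathcal L$ be the Lie derivative along $\nabla b$. In an orthonormal basis,
$$\langle\nabla q^{lm},\nabla b\rangle=\langle\mathcal L\theta^l,\theta^m\rangle+\langle\theta^l,\mathcal L\theta^m\rangle-2\nabla^2b(\theta^l,\theta^m),\qquad\mathcal L\theta=dz-[z,\theta].$$
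Multiply by $\Psi_{lm}(b)$, sum, and integrate using Proposition 3.2(b). The bracket terms contribute $O(\delta\sup|\Psi|)$. Since $\theta$ is co-closed,
$$\int\Psi_{lm}(b)\langle dz^l,\theta^m\rangle\,d\nu=-\int(\Psi'_{lm}-H\Psi_{lm})(b)\,z^lz^m\,d\nu .$$
Finally, use $|z|\le C|\nabla b|$, $\|z\|_2\le C\delta$ and $\|\Psi'(b)\nabla b\|_2=\|\Psi'\|_{L^2(dt)}$. ∎

**Lemma 4.4.** *If $\varepsilon$ is small, then $Q(t)(\xi,\xi)\ge c|\xi|_R^2$ for all $t\in[1,4]$ and $\xi\in\mathfrak n^*$.*

*Proof.* Let $\mathfrak n_i^\perp\subset\mathfrak n^*$ be the annihilator of $\mathfrak n_i$. We assume the bound on $\mathfrak n_i^\perp$, which is vacuous for $i=1$, and prove it on $\mathfrak n_{i+1}^\perp$. Let $\xi\in\mathfrak n_{i+1}^\perp$ be a unit vector. Put $\alpha=\theta^\xi$ and $f=Q(\xi,\xi)$.

*Step 1: a bound on brackets.* Let $\beta$ be the norm of the $2$-form $\xi([\cdot,\cdot])\in\Lambda^2\mathfrak n_i^\perp$. Let $\beta_{lm}$ and $\theta^l$ be components in an orthonormal basis of $\mathfrak n_i^\perp$. Then $d\alpha=-\frac12\sum\beta_{lm}\theta^l\wedge\theta^m$, so $|d\alpha|\le C\beta$ everywhere. On $\Omega[1,4]$, the induction hypothesis gives
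$$|d\alpha|^2=\tfrac12\sum\beta_{lm}\beta_{l'm'}q^{ll'}q^{mm'}\ge c\beta^2-C|q-Q(b)| .$$
Fix a bump function $\zeta\ge0$ supported in $(1,2)$. We have $\int\zeta(b)|d\alpha|^2d\mu=\int\langle\alpha,d^*(\zeta(b)d\alpha)\rangle\, d\mu$ and $|d\alpha(\nabla b,\cdot)|\le C|z|$. Hence
$$\beta^2\le C\delta+C\|\alpha\|_2\sum_l\|\nabla\theta^l\|_{L^2(\Omega[1,2])}. \tag{4.5}$$

*Step 2: smallness spreads across the annulus.* Let $\eta$ be a small constant, assume $\delta\le\eta^2$, and suppose that $f(t_0)\le\eta$ for some $t_0\in[1,4]$. By (4.4), $\log(f+\eta)$ oscillates by at most $C$ on intervals of length $2\eta^2$.

Apply Lemma 4.3 to $\Psi=\chi(f+\eta)^{-1}\xi\otimes\xi$, where $\chi$ is any trapezoidal function on $[1,4]$ of height $1$ with ramps of width $\eta^2$. Here $\|\Psi\|_{W^{1,2}}\le C\eta^{-2}$ and $|\alpha|^2/(f(b)+\eta)\le1+|q-Q(b)|/\eta$. So $\big|\int\chi\,(\log(f+\eta))'dt\big|\le C$.

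It follows that $f\le C\eta$ on $[1,4]$, and so $\|\alpha\|_2^2\le C\eta$. By (4.5), $\beta\le C\eta^{1/4}$.

*Step 3: smallness spreads inward.* Apply (4.3) with a cutoff $\zeta_1$, a function of $b$, equal to $1$ on $\Omega_1$ and to $0$ off $\Omega_2$. This gives $\int|\nabla(\zeta_1|\alpha|)|^2d\mu\le C\eta^{1/2}$. The function $\zeta_1|\alpha|$ vanishes on $\Omega[2,4]$, which has measure at least $c$. So the Poincaré inequality on $B_{C_*}$ gives $\int_{\Omega_1}|\alpha|^2d\mu\le C\eta^{1/2}$.

Choose $a=a(n)\le1$ with $B_{2a}\subset\Omega_1$. By Lemma 4.1, $|\alpha|\le C\eta^{1/4}$ on $B_a$. Integrating (4.2) from $\tilde p$ to $\gamma\tilde p$ gives $|\xi(\log\rho(\gamma))|\le C\eta^{1/4}$ for $\gamma\in\Pi(aR)$. On longer brackets of these logarithms, $|\xi|\le C\beta$.

Thus $|\xi|\le C\eta^{1/4}$ on $K_{aR}\supset cK_R$. For small $\eta$ this contradicts $|\xi|_R=1$. ∎

### Layer determinants

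Return to the original metric, in which the averaged Gram form is $Q^R(t)=R^{-2}Q(t/R)$. For $t\in[R,4R]$ define
$$E_i^R(t)=\log\frac{\det Q^R(t)|_{\mathfrak n_{i+1}^\perp}}{\det Q^R(t)|_{\mathfrak n_i^\perp}}-2(i-1)d_i\log t,$$
with determinants taken relative to $|\cdot|_0$. The ratio is the determinant of the quotient form on $\mathfrak n_{i+1}^\perp/\mathfrak n_i^\perp=(\mathfrak n_i/\mathfrak n_{i+1})^*$.

Let $\lambda_i(R)$ be the maximum of $|X|_R/|X|_0$ on $\mathfrak n_i/\mathfrak n_{i+1}$. Lemma 4.4 and (4.1) give
$$E_i^R\ge-2d_i\log\big(R^i\lambda_i(R)\big)-C\ge-C_M. \tag{4.6}$$

**Lemma 4.5.** $\displaystyle\int_{5R/2}^{7R/2}\big|E_i^R-E_i^{2R}\big|\,\frac{dt}t\le C\delta(2R)$.

*Proof.* Work at scale $R$. Let $\hat F,\hat\theta$ come from scale $2R$, and put $\hat\delta=\delta(2R)\ge\delta/2$. The map $u=F^{-1}\hat F$ descends to $B_{2C_*}$ and satisfies
$$u^{-1}du=\hat\theta-\operatorname{Ad}_{u^{-1}}\theta .$$
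The function $Y=\log u$ is bounded together with its derivative. By (4.4) at both scales, $\|dY(\nabla b)\|_{L^2(\Omega[2,4])}\le C\hat\delta$. So $\bar Y$ oscillates by at most $C\hat\delta$ on $[2,4]$. The level sets of $b$ have diameter at most $C\hat\delta$. Hence $|Y-Y_0|\le C\hat\delta$ on $\Omega[2,4]$ for some bounded constant $Y_0$.

Replace $F$ by $F\exp Y_0$. This changes $\theta$ by a bounded unipotent map preserving each $\mathfrak n_i$, so it preserves $E_i^R$ and all our estimates. Now $|Y|\le C\hat\delta$ and $dY=\hat\theta-\theta+O(\hat\delta)$ on $\Omega[2,4]$.

Pair this identity with $d(\zeta^2Y)$, where $\zeta$ is a cutoff supported in $\Omega[2,4]$ and equal to $1$ on $\Omega[\frac52,\frac72]$. Since $\hat\theta-\theta$ is co-closed, we get $\|\zeta\,dY\|_2\le C\hat\delta$, and therefore $\|\zeta(\hat\theta-\theta)\|_2\le C\hat\delta$.

So the two averaged Gram forms differ by $O(\hat\delta)$ in $L^1[\frac52,\frac72]$. Both are bounded and uniformly positive definite, and the lemma follows. ∎

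## 5. Decay of the relative diameters

Define the scale-invariant measure $d\mathfrak m=d\nu/b$ and the scale-invariant function
$$\kappa=\Big(\lambda_{\max}(b\nabla^2b)-\tfrac12\Big)_++b\,\big|\nabla|\nabla b|^2\big|+\big||\nabla b|^2-1\big| ,$$
where $\lambda_{\max}$ is the largest eigenvalue. When $\kappa$ is small on average, distances grow at most like $\sqrt b$ along the flow of $\nabla b$. We make this precise with the segment inequality, an approach that goes back to [CN, KW].

**Lemma 5.1.** *For each $L\ge4$ there is $\eta=\eta(n,L)>0$ with the following property. Suppose that $\varepsilon\le\eta$, that $R$ is large, and that $\int_{\Omega[R/2,4LR]}\kappa^2d\mathfrak m\le\eta$. Then*
$$\operatorname{diam}\{b=t\}\le C\big(\sqrt L\,\delta(R)+\delta(LR)\big)R\qquad(4R\le t\le LR),$$
*where $C$ does not depend on $L$.*

*Proof.* Work at scale $R$, and put $\ell=\delta(LR)/\sqrt L$. Constants $c_L,C_L$ depend on $n$ and $L$.

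Since $t\delta(t)$ is nondecreasing, $\delta(tR)\le C_L\ell$ for $1\le t\le L$. So slabs of thickness comparable to $\ell$ in $\Omega[\frac12,4L]$ have diameter and $\nu$-measure at most $C_L\ell$. By (4.4), also $\||\nabla b|^2-1\|_{L^2(\Omega[1,4L])}\le C_L\ell$.

By Proposition 3.2(d), choose $\omega=C(\ell+\delta(R))$ such that $d(x,y)\le\omega$ whenever $1\le b(x)\le2$ and $|b(x)-b(y)|\le\ell$. For $1\le b(x)\le2L$ define
$$\Phi(x,y)=\Big(1-\frac{|b(x)-b(y)|}\ell\Big)_+\Big(\frac{d(x,y)}{\sqrt{b(x)}}-\omega\Big)_+ .$$
Then $\Phi=0$ when $b(x)\le2$, and $d(x,y)\le C_L\ell$ wherever $\Phi>0$.

The vector field $Z=(\nabla b(x),\nabla b(y))$ is divergence-free for $\nu\otimes\nu$. For almost every pair with $\Phi>0$, let $T$ be the unit tangent of the minimal geodesic $xy$. Then
$$\big|Z(b(x)-b(y))\big|\le C\int_{xy}\kappa,$$
$$Z\,d(x,y)=\int_{xy}\nabla^2b(T,T)\le\frac{d(x,y)}{2b(x)}+C\int_{xy}\kappa+C_L\ell^2 .$$
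Also $Zb(x)=|\nabla b|^2(x)\ge1-\kappa(x)$. The leading terms in $Z(d/\sqrt{b(x)})$ cancel, and we obtain
$$Z\Phi\le C_L\Big(\int_{xy}\kappa+\ell\kappa(x)+\ell^2\Big)1_{\{\Phi>0\}}\quad\text{a.e.}$$

Fix $t\in[4,L]$. Let $\chi$ be the trapezoidal function supported on $[1,t+\ell]$ and equal to $1$ on $[2,t-\ell]$. The integral of $Z(\chi(b(x))\Phi)$ vanishes, so
$$\frac1{2\ell}\iint_{\{|b(x)-t|<\ell\}}|\nabla b|^2(x)\,\Phi\,d\nu\, d\nu=\iint\chi(b(x))\,Z\Phi\,d\nu\, d\nu\le C_L\ell^2(\sqrt\eta+\ell). \tag{5.1}$$
For the last inequality, divide the range of $b(x)$ into intervals of length $\ell$. For each interval, all relevant $x$ and $y$ lie in one ball of radius and $\nu$-measure at most $C_L\ell$. The doubled balls have overlap at most $C_L$. Apply the segment inequality on each ball and sum.

Now suppose that $x_0,y_0\in\{b=t\}$ satisfy $d(x_0,y_0)\ge2\sqrt L(\omega+\ell)$. Let $B,B'$ be the balls of radius $c\ell\le\ell/2$ about these points, with $c$ so small that $|b-t|\le\ell/4$ on both. Then $\Phi\ge\ell/2$ on $B\times B'$.

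The concentric balls of radius $C_L\ell$ contain a slab of thickness $\ell$. So (3.7) and volume doubling give $\nu(B),\nu(B')\ge c_L\ell$. For small $\ell$,
$$\int_B|\nabla b|^2d\nu\ge\nu(B)-C_L\ell\,\nu(B)^{1/2}\ge c_L\ell .$$
The left side of (5.1) is therefore at least $c_L\ell^2$. Since $\ell\le C_*\eta$, this is impossible for small $\eta$. Hence $\operatorname{diam}\{b=t\}\le2\sqrt L(\omega+\ell)$, which is the claim. ∎

Put $\delta_j=\delta(2^j)$, and fix a large integer $j_0$.

**Corollary 5.2.** *If $\varepsilon$ is small, then for all $J>j_0$,*
$$\sum_{j=j_0}^J\delta_j\le C+C\varepsilon\int_{\Omega[2^{j_0+1},2^J]}\kappa^2d\mathfrak m .$$

*Proof.* Choose a positive integer $m=m(n)$ with $\overline{B}_{C_*R}\subset\Omega_{2^mR}$ for large $R$. Let $L=2^l$ with $l>m$, and let $R=2^j$.

Suppose the integral hypothesis of Lemma 5.1 holds. The ray $\sigma$ meets every level set of $b$, and points of $\Omega_{4R}$ are within $\delta(R)R$ of $\sigma$. So every point of $\Omega_{LR}$ is within $C(\sqrt L\delta_j+\delta_{j+l})R$ of $\sigma$. Since $d(x,\sigma(r(x)))\le2d(x,\sigma)$, we get
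$$\delta_{j+l-m}\le C2^m\big(L^{-1/2}\delta_j+L^{-1}\delta_{j+l}\big).$$
Fix $L=L(n)$ so that the right side is at most $\frac14(\delta_j+\delta_{j+l})$.

If the integral hypothesis fails, we still have $\delta_{j+l-m}\le C_*\varepsilon$. So in both cases
$$\delta_{j+l-m}\le\tfrac14(\delta_j+\delta_{j+l})+C\varepsilon\int_{\Omega[2^{j-1},2^{j+l+2}]}\kappa^2d\mathfrak m .$$
Sum over $j_0+2\le j\le J-l-2$ and absorb the first term. The boundedly many omitted $\delta_j$ are each at most $1$. ∎

## 6. Proof of Proposition 2.3

Write $\mathcal W=\mathcal W(\mathfrak n)$, and suppose that $n\le\mathcal W+1$.

Fix a smooth $\chi:(0,\infty)\to[0,1]$ supported in $[\frac54,\frac72]$ and equal to $1$ on $[\frac74,\frac52]$. Choose it nondecreasing on $[1,2]$, with $\chi(t)+\chi(t/2)=1$ on $[2,4]$. The functions $\chi_j(t)=\chi(2^{-j}t)$ form a partition of unity, and $\int\chi_j\,dt/t=\log2$. In integrals over $M$, $\chi_j$ means $\chi_j(b)$. Write $E_{i,j}=E_i^{2^j}$.

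### Step 1: the inequality at one scale

Put $U=g-2b\nabla^2b$. Then $|U|^2=n+4(b^2|\nabla^2b|^2-b\Delta b)$. By (4.4), $\int\chi_j\,d\mathfrak m=\log2+O(\delta_j)$. By Proposition 3.2(b) and (c),
$$\int\chi_j\big(b|\nabla^2b|^2-\Delta b\big)d\nu\le-\int\chi_j\,d(tH).$$
Therefore
$$\int\chi_j|U|^2d\mathfrak m\le n\log2+4\int\chi_j'\,tH\,dt+C\delta_j. \tag{6.1}$$

At scale $2^j$, let $\Psi_i(t)=\sum\xi\otimes\xi$. The sum is over a $Q(t)$-orthonormal basis of the $Q(t)$-orthogonal complement of $\mathfrak n_i^\perp$ in $\mathfrak n_{i+1}^\perp$. Equivalently,
$$\Psi_i=(Q|_{\mathfrak n_{i+1}^\perp})^{-1}-(Q|_{\mathfrak n_i^\perp})^{-1}.$$
By Lemma 4.4 and (4.4), $\|\Psi_i\|_{W^{1,2}}\le C$. Also, $\langle\Psi_i,Q'\rangle$ is the derivative of the logarithm of the determinant ratio in the definition of $E_i^R$.

Define the scale-invariant nonnegative tensors
$$P_i=\theta^*\Psi_i(b),\qquad U_j=db\otimes db+\sum_i(2i-1)P_i .$$
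By (4.4), the Gram matrix of $db$ and the forms $\theta^\xi$ in these sums is within $C\delta_j$ of the identity in $L^2$. Hence
$$\int\chi_j|U_j|^2d\mathfrak m=(1+\mathcal W)\log2+O(\delta_j).$$
Proposition 3.2(b) and Lemma 4.3 give, respectively,
$$\int\chi_j\langle U,db\otimes db\rangle\,d\mathfrak m=\log2,$$
$$\int\chi_j\langle U,P_i\rangle\,d\mathfrak m=(2i-1)d_i\log2-\int\chi_j'E_{i,j}\,dt+O(\delta_j).$$

Let $e_j=\int\chi_j|U-U_j|^2d\mathfrak m$. Expanding the square and using (6.1),
$$e_j\le(n-1-\mathcal W)\log2+\int\chi_j'\Big(4tH+2\sum_i(2i-1)E_{i,j}\Big)dt+C\delta_j. \tag{6.2}$$

The quantity $e_j$ controls $\kappa$. First, $U_j\ge0$ gives $2b\nabla^2b-g\le|U-U_j|\,g$. Second, $b\nabla|\nabla b|^2=\nabla b-U\nabla b$, while $U_j\nabla b=|\nabla b|^2\nabla b+O(|z|)$. So by (4.4),
$$\int\chi_j\kappa^2d\mathfrak m\le C(e_j+\delta_j^2). \tag{6.3}$$

### Step 2: summation over scales

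The negative part $(\chi_j')_-$ equals $(\chi_{j+1}')_+$. It is a probability density, bounded by $C/t$ and supported in $[\frac52 2^j,\frac72 2^j]$. Put
$$a_{i,J}=\int(\chi_J')_-E_{i,J}\,dt.$$
By (4.6), $a_{i,J}\ge-C_M$. Below, sums over $j$ run from $j_0$ to $J$.

By Lemma 4.5, the determinant terms telescope:
$$\Big|\sum_j\int\chi_j'E_{i,j}\,dt+a_{i,J}\Big|\le C_M+C\sum_j\delta_j. \tag{6.4}$$
The terms containing $tH$ telescope exactly, and $0\le tH\le C$. Since $n\le\mathcal W+1$, (6.2) gives
$$\sum_je_j+2\sum_i(2i-1)a_{i,J}\le C_M+C\sum_j\delta_j .$$
Corollary 5.2 and (6.3) give
$$\sum_j\delta_j\le C+C\varepsilon\sum_j(e_j+\delta_j).$$
The constants $C$ depend only on $n$, so for small $\varepsilon$ the last sum can be absorbed. Using $a_{i,J}\ge-C_M$, we conclude that
$$\sum_{j\ge j_0}\delta_j<\infty,\qquad\sup_Ja_{i,J}<\infty\quad\text{for every }i. \tag{6.5}$$

### Step 3: the first two layers cannot both be bounded

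Work at scale $R=2^j$. For $\xi\in\mathfrak n_2^\perp$, the form $\theta^\xi$ is closed and co-closed. The divergence theorem and Bochner's formula give, for almost every $t\in[1,4]$,
$$Q'(t)(\xi,\xi)=\frac1{A(t)}\int_{\Omega_t}\Delta|\theta^\xi|^2\,d\mathrm{vol}\ge c\int_{\Omega_t}|\nabla\theta^\xi|^2d\mu .$$
Let $\tau_j=\sum_l\|\nabla\theta^l\|^2_{L^2(\Omega[1,2])}$, summed over an orthonormal basis of $\mathfrak n_2^\perp$. Then $\langle\Psi_1,Q'\rangle$ is nonnegative on $[1,4]$ and at least $c\tau_j$ on $[2,4]$. Hence
$$c\tau_j\le-\int\chi_j'E_{1,j}\,dt .$$
By (6.4) and (6.5), $\sum\tau_j<\infty$.

Now apply (4.5) with $i=2$. For every $\xi\in\mathfrak n_3^\perp$ with $|\xi|_R=1$,
$$|\xi([X,Y])|\le C\big(\delta_j+\sqrt{\tau_j}\big)^{1/2}|X|_R|Y|_R .$$
For fixed $X,Y\in\mathfrak n$, the right side is $o(R^{-2})$ as $j\to\infty$, by (4.1). Brackets span $\mathfrak n_2/\mathfrak n_3$, so $R^2\lambda_2(R)\to0$.

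Since $\mathfrak n$ is nonabelian, $d_2\ge1$. So (4.6) gives $a_{2,J}\to\infty$, contradicting (6.5). This proves Proposition 2.3, and hence Theorem A. ∎

## 7. Proof of Theorem B

We use Wei's ansatz [We], as in the $13$-dimensional example of [NPZ1], with exponents adapted to the lower central series.

Let $N$ be the Malcev completion of $\Gamma$, and let $k=\dim N$. Choose a basis $X_1,\dots,X_k$ of $\mathfrak n$ and integers $w_j\ge1$ such that $\mathfrak n_i=\operatorname{span}\{X_j:w_j\ge i\}$. The structure constants $c_{ij}^l$ vanish unless $w_l\ge w_i+w_j$.

Put $m=n-k-1$. The hypothesis $n\ge\mathcal W+2$ says that $m>4\sum w_j(w_j-1)$. Choose $\eta>0$ so small that the numbers $\alpha_j=(1+\eta)w_j-1\ge\eta$ satisfy
$$m\ge4\sum_j\alpha_j(\alpha_j+1). \tag{7.1}$$
Let $\Sigma=\sum\alpha_j$, and let $\vartheta^j$ be the dual left-invariant coframe. In this section $r$ is the radial coordinate on $\mathbb R^{m+1}$, and $u=1+r^2$.

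For small $\lambda\in(0,1)$, define on $\mathbb R^{m+1}\times(\Gamma\backslash N)$ the metric
$$g=dr^2+f^2g_{S^m}+\sum_jh_j^2(\vartheta^j)^2,\qquad f=ru^{-1/4},\qquad h_j=\lambda^{w_j-1}u^{-\alpha_j/2}.$$
It is smooth and complete, and the fundamental group is $\Gamma$. Distance spheres of large radius $R$ have diameter at most $C_M\sqrt R$.

Let $e_j=X_j/h_j$, $s_j=h_j'/h_j=-\alpha_jr/u$ and $\mathcal H=mf'/f+\sum s_j$. We have
$$\frac{f'}f=\frac{1+r^2/2}{ru},\qquad-\frac{f''}f=\frac{6+r^2}{4u^2},\qquad\frac{h_j''}{h_j}=\frac{\alpha_j(\alpha_j+1)r^2-\alpha_j}{u^2}.$$

*Mixed terms.* The Ricci terms between sphere directions and the other directions vanish by $O(m+1)$-invariance. By the Codazzi equation,
$$\mathrm{Ric}(\partial_r,e_j)=\sum_l(s_j-s_l)\langle[e_l,e_j],e_l\rangle=0 ,$$
because $c_{lj}^l=0$.

*Radial direction.* By (7.1),
$$\mathrm{Ric}(\partial_r,\partial_r)=u^{-2}\Big(\tfrac32m+\Sigma+\big(\tfrac m4-\textstyle\sum\alpha_j(\alpha_j+1)\big)r^2\Big)\ge u^{-2}.$$

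*Sphere directions.* Since $0<f'\le1$ and $s_j\le0$, their Ricci curvature is
$$-\frac{f''}f+(m-1)\frac{1-f'^2}{f^2}-\frac{f'}f\sum s_j\ge u^{-2}.$$

*Nilmanifold directions.* Let $\mathrm{Ric}^N_r$ be the Ricci tensor of the left-invariant metric on the fibre at radius $r$. Then
$$\mathrm{Ric}(e_j,e_l)=\mathrm{Ric}^N_r(e_j,e_l)-\delta_{jl}(s_j'+\mathcal Hs_j).$$
Some $\alpha_j$ is at least $1$, so (7.1) gives $m/2-\Sigma-1\ge1$. Hence
$$-(s_j'+\mathcal Hs_j)=\frac{\alpha_j}{u^2}\Big(m+1+\big(\tfrac m2-\Sigma-1\big)r^2\Big)\ge\frac\eta u .$$

The structure constants in the frame $e_j$ are $c_{ij}^lh_l/(h_ih_j)$. When $c_{ij}^l\ne0$ we have $\alpha_l-\alpha_i-\alpha_j\ge1$, and so $h_l/(h_ih_j)\le\lambda u^{-1/2}$. The curvature of a left-invariant metric is quadratic in these structure constants. Thus $|\mathrm{Ric}_r^N|\le C_N\lambda^2/u$, where $C_N$ depends only on $\mathfrak n$ and the chosen basis.

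Choose $\lambda$ with $C_N\lambda^2\le\eta/2$. Then $\mathrm{Ric}\ge\min(1,\eta/2)\,u^{-2}g$ for $r>0$, and by continuity also at $r=0$. ∎

## References

[AG] U. Abresch, D. Gromoll, *On complete manifolds with nonnegative Ricci curvature*, J. Amer. Math. Soc. 3 (1990).

[An] M. Anderson, *On the topology of complete manifolds of non-negative Ricci curvature*, Topology 29 (1990).

[CC] J. Cheeger, T. Colding, *Lower bounds on Ricci curvature and the almost rigidity of warped products*, Ann. of Math. 144 (1996).

[CG] J. Cheeger, D. Gromoll, *The splitting theorem for manifolds of nonnegative Ricci curvature*, J. Differential Geom. 6 (1971).

[CN] T. Colding, A. Naber, *Sharp Hölder continuity of tangent cones for spaces with a lower Ricci curvature bound and applications*, Ann. of Math. 176 (2012).

[Co] T. Colding, *New monotonicity formulas for Ricci curvature and applications. I*, Acta Math. 209 (2012).

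[Ho] S. Honda, *On low-dimensional Ricci limit spaces*, Nagoya Math. J. 209 (2013).

[Hu] H. Huang, *Fundamental groups in the five dimensional Pan–Rong conjecture*, arXiv:2609.09080.

[KW] V. Kapovitch, B. Wilking, *Structure of fundamental groups of manifolds with Ricci curvature bounded below*, arXiv:1105.5955.

[LT] P. Li, L.-F. Tam, *Symmetric Green's functions on complete manifolds*, Amer. J. Math. 109 (1987).

[Mi] J. Milnor, *A note on curvature and fundamental group*, J. Differential Geom. 2 (1968).

[NPZ1] D. Navarro, J. Pan, X. Zhu, *Nonnegative Ricci curvature and virtual abelianness in dimensions less than 12*, arXiv:2606.27724.

[NPZ2] D. Navarro, J. Pan, X. Zhu, *Complete manifolds with nonnegative Ricci curvature and slow relative volume growth*, arXiv:2604.14537.

[Pa] J. Pan, *Nonnegative Ricci curvature, nilpotency, and Hausdorff dimension*, arXiv:2309.01147.

[SC] L. Saloff-Coste, *Uniformly elliptic operators on Riemannian manifolds*, J. Differential Geom. 36 (1992).

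[So] C. Sormani, *Nonnegative Ricci curvature, small linear diameter growth and finite generation of fundamental groups*, J. Differential Geom. 54 (2000).

[We] G. Wei, *Examples of complete manifolds of positive Ricci curvature with nilpotent isometry groups*, Bull. Amer. Math. Soc. 19 (1988).
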